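\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Singularities of normal functions]{Singularities of normal functions on general Jacobians and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study families of curves or principally polarized abelian varieties that dominate their moduli space, with arbitrary degree and ramification.
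For $g\geq 3$, we prove that the first cohomology of the base, with coefficients in any nontrivial irreducible symplectic local system, is detected locally at the boundary.
In particular, every non-torsion normal function in such a local system has a singularity in the sense of Green and Griffiths.
As an application, we prove the analogue of Ivanov's conjecture with these coefficients for all finite index subgroups of the mapping class group; in even weight, the first cohomology vanishes.
\end{abstract}

\maketitle

\section{Introduction}

This paper grew out of the study of subvarieties of minimal class in principally polarized abelian varieties (ppavs) \cite{debarre,schreieder}.
The generic vanishing conjecture, which motivated \cite{schreieder}, has recently been proven by Kr\"amer, Meng, Popa and Schreieder \cite{KMPS}.
Much less is known about the subvarieties of a very general ppav; see \cite{ES} for exponential lower bounds on their classes.

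The main tool for studying such subvarieties is degeneration, and it meets a basic difficulty.
A cycle on a very general Jacobian or ppav is only defined over a ramified cover of the moduli space, and there is no control over that cover.
It is therefore unclear how much of the cycle can be seen at the boundary.
For instance, two homologous cycles, such as the minimal class subvarieties $W_d(C)$ and $-W_d(C)$ of a Jacobian, are compared by a normal function.
Its trace at the boundary is the \emph{singularity} of Green and Griffiths \cite{GG}.
There is no general method for showing that singularities exist.
Indeed, for the normal functions attached to primitive Hodge classes and hyperplane sections of large degree, their existence is equivalent to the Hodge conjecture \cite{GG,BFNP,dCM}.

We prove that singularities always exist on covers of $\mathcal M_g$ and $\mathcal A_g$.
Let $S$ be a smooth quasi-projective variety.
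By a \emph{dominant family} over $S$ we mean a family of smooth projective curves of genus $g$, or of ppavs of dimension $g$, whose classifying map to $\mathcal M_g$, respectively $\mathcal A_g$, is dominant.
The first homology of the fibres forms a symplectic local system $\HH$, and so each representation $\V$ of $\Sp_{2g}$ over $\Q$ gives a local system on $S$, which we denote by the same letter.
If $j:S\to\overline S$ is a compactification, then the singularity of $\nu\in H^1(S,\V)$ at $s\in\overline S$ is its image in $(R^1j_*\V)_s$, that is, its restriction to $B\cap S$ for a small neighbourhood $B$ of $s$.

\begin{theorem}\label{thm:main}
Let $g\geq 3$, let $S$ be the base of a dominant family, and let $j:S\to\overline S$ be any compactification.
Let $\V$ be a representation of $\Sp_{2g}$ without nonzero invariants.
Then each nonzero class in $H^1(S,\V)$ has a nonzero singularity at some point of $\overline S$.
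Equivalently,
$$
H^1(\overline S,j_*\V)=0 .
$$
\end{theorem}

No assumption is made on the degree or the ramification of the classifying map.
The statement fails for trivial coefficients, because the moduli spaces have ramified covers with positive irregularity.
It also fails for $g=1$, where a multiple of any section of an elliptic surface meets the identity component of every fibre.

Our first application says that degenerations detect Abel--Jacobi invariants.

\begin{theorem}\label{thm:cycles}
Let $g\geq 3$, let $S\subseteq\overline S$ be as in Theorem \ref{thm:main}, and let $\mathcal A\to S$ be the family of ppavs, respectively of Jacobians.
\begin{enumerate}
\item Let $\mathcal Y\to\overline S$ be a proper morphism from a smooth variety which restricts to $\mathcal A$ over $S$.
If the class of a codimension $p$ cycle on $\mathcal Y$ vanishes in $H^{2p}(\mathcal Y_s,\Q)$ for all $s\in\overline S$, then its normal function on $S$ is torsion.\label{item:cycle}
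\item If $\mathcal A$ extends to a semiabelian scheme over $\overline S$, then every section of that scheme is torsion.\label{item:section}
\item In the case of curves, suppose that the family extends to a family of stable curves over $\overline S$.
If a line bundle on the total space has degree zero on each component of each fibre, then a positive power of it is pulled back from $\overline S$.\label{item:bundle}
\end{enumerate}
\end{theorem}

For the moduli spaces with level structure, all sections are torsion by theorems of Silverberg \cite{silverberg} and Hain \cite{hain-torelli}; see also \cite{mok-to}.
On ramified covers, the Mordell--Weil rank can be arbitrarily large.
Items (\ref{item:section}) and (\ref{item:bundle}) show that it is always accounted for by the components of the degenerate fibres.

Our second application concerns the covers of $\mathcal M_g$ that are unramified, but not necessarily given by a level structure.
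For a pants decomposition $P$ of a closed surface of genus $g$, let $\Tw(P)\subset\Mod_g$ be the abelian subgroup of the mapping class group generated by the Dehn twists along $P$.

\begin{theorem}\label{thm:mcg}
Let $g\geq 3$, let $\Gamma\subseteq\Mod_g$ be any subgroup of finite index, and let $\V$ be a nontrivial irreducible representation of $\Sp_{2g}$.
\begin{enumerate}
\item The restriction map $H^1(\Gamma,\V)\to\prod_P H^1(\Gamma\cap\Tw(P),\V)$ is injective.\label{item:twist}
\item If $-1\in\Sp_{2g}$ acts trivially on $\V$, then $H^1(\Gamma,\V)=0$.\label{item:even}
\end{enumerate}
\end{theorem}

Item (\ref{item:even}) applies to both summands of $\mathfrak{sl}_{2g}$, and so the symplectic representation of any finite index subgroup of $\Mod_g$ is infinitesimally rigid in $\operatorname{SL}_{2g}$.
For subgroups that contain the Torelli group, $H^1(\Gamma,\V)$ was computed by Hain \cite{hain-torelli}, using Johnson's theorem \cite{johnson}.
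For trivial coefficients, the map in item (\ref{item:twist}) is zero \cite{bridson,putman}, so that its injectivity is Ivanov's conjecture $H^1(\Gamma,\Q)=0$ \cite{ivanov}.
Our method does not prove that conjecture.
Nor does it settle Debarre's minimal class conjecture, or improve the bounds in \cite{ES}.

The proof of Theorem \ref{thm:main} follows the pattern of \cite[Section 3]{schreieder}, which goes back to Ran \cite{ran}: we push a class forward to a space where it must be a multiple of a known class, and we compute the multiple in two ways.
Here the class is the cup product $\nu\cup\overline\nu$, and its pushforward to the moduli space is a multiple of the Hodge class $\lambda$.
For normal functions, this product is the Chern class of the biextension bundle studied by Hain and Reed \cite{hain-reed}, whose behaviour at singularities is analysed in \cite{hain-normal,BP}.
The Hodge--Riemann relations show that the multiple is nonzero.
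The new ingredient is Theorem \ref{thm:key} below, which forces it to be zero if $\nu$ has no singularities.
For $\mathcal A_g$, the essential case is $\V=\HH$, as infinitesimal arguments going back to Nori exclude most other normal functions; cf.\ \cite{fakhruddin}.

\textbf{Notation and Conventions.}
We work over $\C$ and use the analytic topology.
Varieties are irreducible.
Throughout, $g\geq3$.
It suffices to treat irreducible representations, and so $\V$ will be nontrivial and irreducible.

\section{Preliminaries}

\subsection{The Gysin map}
Let $\pi:T\to X$ be a proper morphism of smooth varieties, with Gysin map $\pi_*$.
Let $i:Z\to X$ be a morphism, and let $p:Y\to T$ and $q:Y\to Z$ be the projections of $Y:=T\times_XZ$.
The space $Y$ may be singular and of excess dimension.

\begin{lemma}\label{lem:gysin}
If $\alpha\in H^*(T,\C)$ and $\beta\in H^*(Z,\C)$ satisfy $p^*\alpha\cup q^*\beta=0$, then $i^*\pi_*\alpha\cup\beta=0$.
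\end{lemma}

\begin{proof}
Put $e=\dim T-\dim X$.
The Gysin map is induced by a morphism $R\pi_*\C_T\to\C_X[-2e]$.
By proper base change, its pullback to $Z$ is a morphism $Rq_*\C_Y\to\C_Z[-2e]$.
This induces an $H^*(Z,\C)$-linear map $H^*(Y,\C)\to H^{*-2e}(Z,\C)$ which sends $p^*\alpha$ to $i^*\pi_*\alpha$.
\end{proof}

\subsection{Hodge theory}\label{subsec:hodge}
The representation $\V$ is a direct summand of $\HH^{\otimes w}$ for some $w\geq1$, and $-1$ acts on it by $(-1)^w$.
We identify $\HH$ with its dual.
Then $\V$ underlies a variation of Hodge structure of weight $w$, polarized by an $\Sp_{2g}$-invariant form $Q$.
We use the following two facts.

By Saito \cite{saito}, $H^1(S,\V)$ and the stalks $(R^1j_*\V)_s$ carry mixed Hodge structures, and pullback maps as well as the maps $H^1(S,\V)\to(R^1j_*\V)_s$ are morphisms of mixed Hodge structures.

On a smooth projective curve $D$, the Hodge structure $H^1(D,\V)$ is pure of weight $w+1$ and polarized by the cup product \cite{zucker}.
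In particular, $\int_DQ(\nu,\overline\nu)\neq0$ for each nonzero class $\nu\in H^1(D,\V_\C)$ of pure Hodge type.

\subsection{The moduli spaces}\label{subsec:moduli}
We fix a smooth variety $X$, a finite group $G$ acting on $X$, and a semiabelian scheme $\mathcal G\to X$ with $\gamma^*\mathcal G\simeq\mathcal G$ for all $\gamma\in G$, as follows.
\begin{enumerate}[(a)]
\item In the case of curves, $X$ is Looijenga's smooth projective Galois cover of $\overline M_g=X/G$ \cite{looijenga}.
It carries a family of stable curves, and $\mathcal G$ is its relative $\Pic^0$.
The locus $X^\circ$ of smooth curves is the quotient of Teichm\"uller space by a torsion-free subgroup $\Gamma_0\subset\Mod_g$ of finite index.
The space $H^2(X,\Q)^G$ is spanned by $\lambda$ and the boundary classes $\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$ \cite{harer,AC}.\label{case:curves}
\item In the case of ppavs, $X$ is Mumford's partial compactification of the moduli space $X^\circ=\mathcal A_g(3)$ of ppavs with level three structure, and $G=\Sp_{2g}(\Z/3)$ \cite{mumford,FC}.
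The boundary $\delta=X\setminus X^\circ$ is a disjoint union of divisors, permuted transitively by $G$.
Each of them is a copy of the universal abelian scheme over $\mathcal A_{g-1}(3)$, over which $\mathcal G$ is the extension by $\mathbb G_m$ classified by a nonzero multiple of the tautological section.
The space $H^2(X,\Q)^G$ is spanned by $\lambda$ and $\delta$.\label{case:ppav}
\end{enumerate}
The last assertion follows from $H^2(\mathcal A_g,\Q)=\Q\lambda$.
Indeed, the first rational cohomology of the Torelli group has no invariants \cite{johnson}, and so $H^2(\mathcal A_g,\Q)$ injects into $H^2(\mathcal M_g,\Q)=\Q\lambda$.

For a morphism $\pi:T\to X$ we put $T^\circ:=\pi^{-1}(X^\circ)$.

\begin{lemma}\label{lem:curve}
Let $T$ be a smooth quasi-projective variety with a very ample class $\kappa$, and let $\pi:T\to X$ be proper and surjective, with $e=\dim T-\dim X$.
Then there are a $G$-invariant smooth projective curve $C\subset X^\circ$ and a smooth projective curve $D\subset T^\circ$ such that
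\begin{enumerate}
\item $\int_D\alpha=\int_C\pi_*(\alpha\cup\kappa^e)$ for all $\alpha\in H^2(T,\C)$;
\item $H^1(T^\circ,\V)\to H^1(D,\V)$ is injective.
\end{enumerate}
In particular, $H^1(T^\circ,\V)$ is pure of weight $w+1$.
\end{lemma}

\begin{proof}
A projective embedding of the Satake compactification of $\mathcal A_g$ gives a $G$-invariant morphism $X\to\mathbb P^N$, generically finite onto its image.
The boundary has codimension at least two in the closure of the image: its dimension is at most $3g-5$ in case (\ref{case:curves}), and its codimension is $g$ in case (\ref{case:ppav}).
The preimage of a general linear subspace of codimension $\dim X-1$ is therefore a $G$-invariant smooth projective curve $C\subset X^\circ$.

By Bertini's theorem and \cite[Theorem 1.1]{FL}, $\pi^{-1}(C)$ is a smooth connected projective variety whose fundamental group surjects onto $\pi_1(T^\circ)$.
Let $D$ be its intersection with $e$ general hyperplanes of class $\kappa$.
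The first item is the projection formula.
The second holds because $\pi_1(D)\to\pi_1(T^\circ)$ is surjective by the Lefschetz theorem.
\end{proof}

\subsection{Test families}\label{subsec:test}
A \emph{test family} is a morphism $i:Z\to X$ from a smooth projective variety such that $i^*\mathcal G$ is an extension
$$
0\longrightarrow\mathbb G_m^r\longrightarrow i^*\mathcal G\longrightarrow\mathcal A'\longrightarrow0 ,
$$
where $r\geq1$ and $\mathcal A'$ is an abelian scheme of relative dimension $h=g-r\geq1$.
Taking the first homology of the fibres gives an extension of local systems
\begin{equation}\label{eq:ext}
0\longrightarrow I\longrightarrow H_1(i^*\mathcal G)\longrightarrow\HH'\longrightarrow0
\end{equation}
on $Z$, with $I=\Q^r$.
Let $\mathfrak n:=\Hom(\HH',I)$, which has rank $m:=2hr$, and let $b\in H^1(Z,\mathfrak n)$ be the class of (\ref{eq:ext}).
As $b$ has odd degree, its $m$-th cup power is alternating, and so it is a class
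$$
\beta:=b^m\in H^m(Z,\Lambda^m\mathfrak n)\simeq H^m(Z,\Q).
$$

In our examples, $\mathcal A'$ is the pullback of a principally polarized abelian scheme $\mathcal J\to B$.
The extension $i^*\mathcal G$ is then classified by a morphism $\varphi:Z\to\mathcal J^r$ to the $r$-fold fibre product.
Up to sign, $b$ is the pullback of the tautological class in $H^1(\mathcal J^r,\mathfrak n)$, which restricts to the identity of $H_1$ on each fibre.
Hence
\begin{equation}\label{eq:beta}
\beta=\varphi^*\beta',
\end{equation}
where $\beta'\in H^m(\mathcal J^r,\Q)$ restricts to a nonzero class of top degree on each fibre, and $[k]^*\beta'=k^m\beta'$ for all integers $k$.

\section{Cup products along the boundary}\label{sec:key}

Let $\pi:T\to X$ be a proper surjective morphism from a smooth variety, and let $j:T^\circ\to T$ be the inclusion.
Since $j_*\C=\C$, the form $Q$ induces a cup product
$$
Q:H^1(T,j_*\V_\C)\times H^1(T,j_*\V_\C)\longrightarrow H^2(T,\C).
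$$
The following result is the main step towards Theorem \ref{thm:main}.

\begin{theorem}\label{thm:key}
Let $\nu,\mu\in H^1(T,j_*\V_\C)$ and $\alpha\in H^*(T,\C)$.
Then, for each test family $i:Z\to X$,
$$
i^*\pi_*\big(Q(\nu,\mu)\cup\alpha\big)\cup\beta=0 .
$$
\end{theorem}

We prove it in the rest of this section, using the notation of Section \ref{subsec:test}.

\subsection{Linear algebra}
Let $H$ be the standard representation of $\Sp_{2g}$ and let $I\subset H$ be isotropic of dimension $r$, with $1\leq r<g$.
Choose a decomposition $H=H_{-1}\oplus H_0\oplus H_1$ with $H_{-1}=I$, where $H_1$ is isotropic and $H_0=(H_{-1}\oplus H_1)^\perp$.
The element $\eta\in\mathfrak{sp}_{2g}$ that acts on $H_k$ by $k$ defines gradings
$$
\mathfrak{sp}_{2g}=\bigoplus_{k=-2}^2\mathfrak g_k,\qquad\V=\bigoplus_k\V_k .
$$
Here $\mathfrak g_{-1}\simeq\Hom(H_0,I)$ and $\mathfrak g_{-2}\simeq\Sym^2I$.
Since $H_0\neq0$, we have $\mathfrak g_{-2}=[\mathfrak g_{-1},\mathfrak g_{-1}]$.

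The stabilizer $R$ of $I$ preserves the subspaces $W_k:=\bigoplus_{l\leq k}\V_l$.
The subgroup that acts trivially on $I^\perp$ is $\exp\mathfrak g_{-2}$, and
$$
R/\exp\mathfrak g_{-2}=L\ltimes\mathfrak g_{-1},\qquad L=\operatorname{GL}(I)\times\Sp(H_0).
$$
This quotient acts on the extension
\begin{equation}\label{eq:E}
0\longrightarrow\V_{-1}\longrightarrow\mathbb E:=W_0/W_{-2}\longrightarrow\V_0\longrightarrow0,
\end{equation}
with $x\in\mathfrak g_{-1}$ acting by $1+x$.
The restriction of $Q$ to $W_0$ factors through $\V_0$.

\begin{lemma}\label{lem:linear}
The following hold.
\begin{enumerate}
\item If $N\in\mathfrak g_{-2}$ induces an isomorphism $H_1\to H_{-1}$, then its kernel on $\V$ lies in $W_0$.\label{item:ker}
\item Let $u:\mathfrak g_{-1}^{\otimes m}\otimes\V_0\to\mathfrak g_{-1}^{\otimes(m-1)}\otimes\V_{-1}$ be given by the action of the last factor, where $m=\dim\mathfrak g_{-1}$.
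Then the restriction of $u$ to $\Lambda^m\mathfrak g_{-1}\otimes\V_0$ has an $L$-equivariant left inverse.\label{item:split}
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $N$ and $\eta$, together with the inverse map $H_{-1}\to H_1$, form an $\mathfrak{sl}_2$-triple.
So $N$ is injective on $\V_k$ for $k>0$, which proves item (\ref{item:ker}).

Since $L$ is reductive, it suffices to show that the map in item (\ref{item:split}) is injective.
If $x_1,\dots,x_m$ is a basis of $\mathfrak g_{-1}$, then up to a nonzero constant this map is
$$
x_1\wedge\dots\wedge x_m\otimes v\longmapsto\sum_k\pm\,x_1\wedge\dots\wedge\widehat{x_k}\wedge\dots\wedge x_m\otimes x_kv .
$$
Suppose that $0\neq v\in\V_0$ gives an element of the kernel.
Then $v$ is annihilated by $\mathfrak g_{-1}$, hence also by $\mathfrak g_{-2}$.
As $v$ generates $\V$, the Poincar\'e--Birkhoff--Witt theorem shows that all eigenvalues of $\eta$ on $\V$ are nonnegative.
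Their sum is zero, and so $\eta$ acts trivially.
This is impossible, because $\mathfrak{sp}_{2g}$ is simple and $\V$ is nontrivial.
\end{proof}

\subsection{Restriction to the boundary}
We recall the topology of a degeneration to semiabelian varieties; see \cite[Chapter III]{FC}.
On a small ball around $x\in i(Z)$, the homology of $\mathcal G_x$ is identified with the subsystem of $\HH$ of local monodromy invariants.
It equals $I^\perp$, where $I$ is the homology of the torus in $\mathcal G_x$.
The monodromy along any holomorphic disc that is centred at $x$, and otherwise lies in $X^\circ$, is $\exp N$ with $N:\HH/I^\perp\to I$ an isomorphism.

Since the toric rank is constant on $i(Z)$, these local subsystems agree near $i(Z)$.
They therefore glue to an isotropic subsystem $I\subset\HH$ on $U\cap X^\circ$, for a connected open neighbourhood $U$ of $i(Z)$, and $I^\perp$ extends to a local system on $U$ whose pullback to $Z$ is $H_1(i^*\mathcal G)$.

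It follows that $W_0$ is a subsystem of $\V$ on $U\cap X^\circ$, and that all local monodromies in $U$ lie in $\exp\mathfrak g_{-2}$.
Hence (\ref{eq:E}) extends to an exact sequence of local systems on $U$.
We pull it back to $Z$ and keep the notation.
Its extension class is the image of $b$ under the action map $\mathfrak n\to\Hom(\V_0,\V_{-1})$.

Let $Y=T\times_XZ$, with projections $p$ and $q$.

\begin{lemma}\label{lem:sheaf}
There is a morphism of sheaves $p^*j_*\V\to q^*\mathbb E$ on $Y$ such that the pairing $Q$ on $p^*j_*\V$ is induced by the pairing on the quotient $q^*\V_0$ of $q^*\mathbb E$.
\end{lemma}

\begin{proof}
On $\pi^{-1}(U)$ we have morphisms
$$
j_*\V\longleftarrow j_*W_0\longrightarrow j_*\mathbb E=\pi^*\mathbb E .
$$
It suffices to show that the injection on the left is surjective on the stalk at each point $t\in\pi^{-1}(i(Z))$.
Choose a disc in $T$ that is centred at $t$ and otherwise lies in $T^\circ$.
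A germ of $j_*\V$ at $t$ is invariant under the monodromy $\exp N$ along this disc.
By item (\ref{item:ker}) of Lemma \ref{lem:linear}, it takes values in $W_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
Let $\nu_0,\mu_0\in H^1(Y,q^*\V_{0,\C})$ be the images of $\nu$ and $\mu$.
By Lemma \ref{lem:sheaf},
$$
p^*Q(\nu,\mu)=Q(\nu_0,\mu_0),
$$
and $\nu_0$ lifts to $H^1(Y,q^*\mathbb E_\C)$.
So $\nu_0$ is killed by the connecting homomorphism of (\ref{eq:E}), that is,
$$
q^*b\cdot\nu_0=0\quad\text{in }H^2(Y,q^*\V_{-1,\C}).
$$
Multiplying by $q^*b^{m-1}$ gives $u(q^*b^m\cup\nu_0)=0$.
The class $b^m$ has coefficients in $\Lambda^m\mathfrak n$, and the monodromy of $\mathfrak n$, $\V_0$ and $\V_{-1}$ factors through $L$.
Item (\ref{item:split}) of Lemma \ref{lem:linear} therefore gives
$$
q^*\beta\cup\nu_0=0 .
$$
Hence $p^*\big(Q(\nu,\mu)\cup\alpha\big)\cup q^*\beta=0$, and Lemma \ref{lem:gysin} concludes the proof.
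\qed

\section{Proof of Theorem \ref{thm:main}}

We first show that test families detect the Hodge class.

\begin{proposition}\label{prop:test}
Let $\xi\in H^2(X,\C)^G$ satisfy $i^*\xi\cup\beta=0$ for all test families.
Then $\xi$ is a linear combination of boundary classes.
\end{proposition}

\subsection{The case of curves}
Write $\xi=a\lambda-\sum_kc_k\delta_k$.

Consider a stable curve of compact type and genus $h$ with marked points $p_1,q_1,\dots,p_r,q_r$, where $h+r=g$.
Gluing $p_k$ to $q_k$ for all $k$ gives a stable curve of genus $g$.
Its generalized Jacobian is an extension of the Jacobian of the original curve by $\mathbb G_m^r$.
If the original curve is smooth, the extension is classified by the divisor classes $q_k-p_k$.
After an alteration of the base, any family of such pointed curves over a projective variety thus gives a test family.
We use two of them.

\emph{The first family.}
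Let $h=1$ and $r=g-1\geq2$.
Fix an elliptic curve $E$ and distinct points $o_2,\dots,o_r\in E$.
For $(y_1,\dots,y_r,t)\in E^r\times E$, put
$$
p_1=t,\quad q_1=t+y_1,\qquad p_k=o_k,\quad q_k=o_k+y_k\quad(k\geq2).
$$
Stable reduction gives a test family over an alteration $Z$ of $E^r\times E$, and $\varphi:Z\to E^r$ is the first projection.
By (\ref{eq:beta}), $\xi$ has degree zero on a general fibre of $\varphi$.
So it has degree zero on the family $F$ obtained by fixing general $y_1,\dots,y_r$ and varying $t$.

In $F$, one of the two moving points meets one of the $2(r-1)$ fixed points for $4(r-1)$ distinct values of $t$.
The stable pointed family is the blow-up of $E\times E$ in these intersection points.
The self-intersections of its $2r$ sections add up to $-8(r-1)$, and each blow-up creates one node, which is nonseparating after gluing.
Hence
$$
\delta_0\cdot F=-8(r-1)+4(r-1)\neq0,\qquad\lambda\cdot F=0,\qquad\delta_k\cdot F=0\quad(k\geq1).
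$$
This shows that $c_0=0$.

\emph{The second family.}
Let $h=2$ and $r=g-2\geq1$.
The boundary of the Satake compactification of $\mathcal A_2$ has codimension two.
So there is a smooth projective curve $B$ with a generically smooth family $\mathcal C\to B$ of stable genus two curves of compact type, whose Hodge class has positive degree.
Let $\mathcal J\to B$ be its Jacobian.
Allowing all $2r$ marked points to vary gives a test family over an alteration $Z$ of the $2r$-fold fibre product of $\mathcal C$ over $B$.

The difference map of a smooth genus two curve is surjective, and so $\varphi:Z\to\mathcal J^r$ is generically finite and surjective.
The class $i^*\lambda$ is the pullback of the Hodge class of $B$.
By (\ref{eq:beta}), it follows that
$$
\int_Zi^*\lambda\cup\beta\neq0 .
$$

For $k\geq1$, the class $i^*\delta_k$ is represented by a divisor supported on the locus where the glued curve has a separating node.
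Such a node divides the genus two curve into two parts, and each pair $p_l,q_l$ lies in one of them.
If one part has genus zero, then by stability it contains such a pair, and the $l$-th coordinate of $\varphi$ vanishes.
If both parts have genus one, then we are over one of finitely many points of $B$, and the first coordinate of $\varphi$ lies on an elliptic curve in the corresponding abelian surface.
In both cases the image under $\varphi$ has codimension at least two in $\mathcal J^r$.
So $\varphi_*i^*\delta_k=0$, and $\int_Zi^*\delta_k\cup\beta=0$ by (\ref{eq:beta}).
Together with $c_0=0$, this proves $a=0$.

\subsection{The case of abelian varieties}
Write $\xi=a\lambda-c\delta$.
Since $g-1\geq2$, there is a smooth projective curve $B\subset\mathcal A_{g-1}(3)$ with $\lambda\cdot B>0$.
Let $Z\to B$ be the restriction of the universal abelian scheme, embedded in a boundary divisor of $X$.
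This is a test family with $r=1$.
By (\ref{eq:beta}), $\beta$ is nonzero on the fibres and satisfies $[k]^*\beta=k^m\beta$.

By the Leray spectral sequence, $H^2(Z,\C)$ is the sum of the eigenspaces of $[2]^*$ with eigenvalues $1$, $2$ and $4$, and the first of them is $H^2(B,\C)$.
The other two restrict to zero on the zero section.
They also pair trivially with $\beta$, because $[2]$ has degree $2^m$.
The assumption on $\xi$ therefore says that $\xi$ has degree zero on the zero section $B\subset Z$.

The products of the Tate curve over a disc $\Delta$ with the fibres of $Z\to B$ define a map $\Delta\times B\to X$.
It identifies $\{0\}\times B$ with the zero section, and it pulls $\delta$ back to a multiple of $\{0\}\times B$.
Hence $\delta\cdot B=0$, while $\lambda\cdot B>0$.
This gives $a=0$ and completes the proof of Proposition \ref{prop:test}.
\qed

\subsection{Conclusion}
The two assertions of Theorem \ref{thm:main} are equivalent by the exact sequence
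\begin{equation}\label{eq:leray}
0\longrightarrow H^1(\overline S,j_*\V)\longrightarrow H^1(S,\V)\longrightarrow H^0(\overline S,R^1j_*\V).
\end{equation}
Suppose that some nonzero class in $H^1(S,\V)$ has no singularities.

Choose a smooth variety $S'$ with a generically finite dominant map to $S$ and a dominant map to $X^\circ$, such that the two induced families on $S'$ are isomorphic.
Choose a smooth projective compactification $\overline S{}'$ which maps to $\overline S$ and to a projective compactification of $X$.
Let $T\subseteq\overline S{}'$ be the preimage of $X$, so that $\pi:T\to X$ is proper and surjective.

The pullback of our class to $S'$ is nonzero.
Indeed, first cohomology injects into that of a dense Zariski open subset, and rationally also into that of a finite \'etale cover.
The pullback has no singularities on $\overline S{}'$.
As $T$ is smooth and $\V$ extends to $T^\circ$, the direct images of $\V$ from $S'$ and from $T^\circ$ to $T$ agree.
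Writing $j:T^\circ\to T$ from now on, we conclude from (\ref{eq:leray}) that
$$
K:=H^1(T,j_*\V)\neq0 .
$$

By (\ref{eq:leray}) and Section \ref{subsec:hodge}, $K$ is a sub-Hodge structure of $H^1(T^\circ,\V)$, which is pure by Lemma \ref{lem:curve}.
Pick a nonzero class $\nu\in K_\C$ of pure Hodge type.
In the notation of Lemma \ref{lem:curve}, put
$$
\xi:=\sum_{\gamma\in G}\gamma^*\pi_*\big(Q(\nu,\overline\nu)\cup\kappa^e\big)\in H^2(X,\C)^G .
$$
The restriction of $\nu$ to $D$ is nonzero and of pure type.
Since $C$ is $G$-invariant, the Hodge--Riemann relations give
$$
\int_C\xi=|G|\int_DQ(\nu,\overline\nu)\neq0 .
$$

On the other hand, if $i:Z\to X$ is a test family, then so is $\gamma\circ i$, with the same class $\beta$ up to sign.
Theorem \ref{thm:key} thus shows that $i^*\xi\cup\beta=0$ for all test families.
By Proposition \ref{prop:test}, $\xi$ is a combination of boundary classes.
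As $C$ does not meet the boundary, $\int_C\xi=0$.
This contradiction proves Theorem \ref{thm:main}.
\qed

\section{Applications}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
The monodromy group of a dominant family has finite index in $\Sp_{2g}(\Z)$, and so the local system $\Lambda^{2p-1}\HH$ has no global sections.
An admissible normal function in it is therefore torsion if its class in $H^1(S,\Lambda^{2p-1}\HH)$ vanishes \cite{zucker,saito-nf}.
The representation $\Lambda^{2p-1}\HH$ has no invariants, as $-1$ acts by $-1$.
By Theorem \ref{thm:main}, it suffices to check in each case that the normal function has no singularities.

In item (\ref{item:cycle}), the class of the normal function is the image of the cycle class under the Leray spectral sequence of $\mathcal A\to S$, and this description is compatible with restriction to open subsets.
By proper base change, the cycle class vanishes over a small neighbourhood of each point of $\overline S$.
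So all singularities vanish.

In item (\ref{item:section}), the class of a section is the obstruction to lifting it along the exponential map to the Lie algebra bundle.
A section of the semiabelian scheme has such a lift near each point of $\overline S$, and so it has no singularities.

In item (\ref{item:bundle}), the line bundle defines a section of the semiabelian scheme $\Pic^0$ over $\overline S$.
This section is torsion by item (\ref{item:section}), and the claim follows from the seesaw principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mcg}]
Restriction to a subgroup of finite index is injective in rational cohomology.
We may therefore assume that $\Gamma$ lies in the group $\Gamma_0$ of Section \ref{subsec:moduli}.
The quotient $S$ of Teichm\"uller space by $\Gamma$ is then a finite \'etale cover of $X^\circ$, and $H^1(\Gamma,\V)=H^1(S,\V)$.

Let $\overline S$ be the normalization of $X$ in $S$.
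A point of $\overline S\setminus S$ is obtained by pinching a multicurve, which we complete to a pants decomposition $P$.
The image in $\Gamma$ of the local fundamental group at this point has a subgroup of finite index that lies in $\Tw(P)$.
So a class that vanishes on all $\Gamma\cap\Tw(P)$ has no singularities, and item (\ref{item:twist}) follows from Theorem \ref{thm:main}.

For item (\ref{item:even}), the weight $w$ is even.
Lemma \ref{lem:curve}, applied to a resolution of $\overline S$ that is an isomorphism over $S$, shows that $H^1(S,\V)$ is pure of odd weight $w+1$.

Fix a pants decomposition $P$.
Take an \'etale chart of $\overline{\mathcal M}_g$ at the curve obtained by pinching $P$, and adjoin sufficiently divisible roots of the parameters of the $3g-3$ nodes.
After passing to an \'etale neighbourhood, we get a smooth pointed variety $(U,o)$ whose locus $j:U^\circ\to U$ of smooth curves is the complement of a normal crossing divisor and maps to $S$.
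Its local fundamental group at $o$ is identified with a subgroup of finite index in $\Gamma\cap\Tw(P)$.

The mixed Hodge structure $(R^1j_*\V)_o$ is computed by the Koszul complex of the monodromy logarithms on the limit mixed Hodge structure $\V_{\lim}$ \cite{saito}.
It is thus a subquotient of $\V_{\lim}(-1)^{\oplus(3g-3)}$.
All components of the pinched curve are rational, and so $\HH_{\lim}$ has only the weights $0$ and $2$.
Consequently, $(R^1j_*\V)_o$ has only even weights, and the morphism $H^1(S,\V)\to(R^1j_*\V)_o$ is zero.
Every class in $H^1(\Gamma,\V)$ therefore vanishes on $\Gamma\cap\Tw(P)$ for all $P$, and we conclude by item (\ref{item:twist}).
\end{proof}

\begin{remark}
In the case of ppavs, the proof uses only the partial compactification $X$.
Hence, if $\overline S$ maps to the Satake compactification, a nonzero singularity can always be found at a point that lies over $\mathcal A_g\sqcup\mathcal A_{g-1}$.
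\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} E.\ Arbarello and M.\ Cornalba, {\em Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ.\ Math.\ IH\'ES \textbf{88} (1998), 97--127.

\bibitem{bridson} M.\ R.\ Bridson, {\em Semisimple actions of mapping class groups on CAT(0) spaces}, in: Geometry of Riemann surfaces, LMS Lecture Note Ser.\ \textbf{368} (2010), 1--14.

\bibitem{BFNP} P.\ Brosnan, H.\ Fang, Z.\ Nie and G.\ Pearlstein, {\em Singularities of admissible normal functions}, Invent.\ Math.\ \textbf{177} (2009), 599--629.

\bibitem{BP} P.\ Brosnan and G.\ Pearlstein, {\em Jumps in the Archimedean height}, Duke Math.\ J.\ \textbf{168} (2019), 1737--1842.

\bibitem{dCM} M.\ A.\ de Cataldo and L.\ Migliorini, {\em On singularities of primitive cohomology classes}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{137} (2009), 3593--3600.

\bibitem{debarre} O.\ Debarre, {\em Minimal cohomology classes and Jacobians}, J.\ Alg.\ Geom.\ \textbf{4} (1995), 321--335.

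\bibitem{ES} P.\ Engel and S.\ Schreieder, {\em On the degree of subvarieties on abelian varieties}, Preprint 2026, arXiv:2606.31894.

\bibitem{fakhruddin} N.\ Fakhruddin, {\em Algebraic cycles on generic abelian varieties}, Compos.\ Math.\ \textbf{100} (1996), 101--119.

\bibitem{FC} G.\ Faltings and C.-L.\ Chai, {\em Degeneration of abelian varieties}, Springer, Berlin, 1990.

\bibitem{FL} W.\ Fulton and R.\ Lazarsfeld, {\em Connectivity and its applications in algebraic geometry}, Lecture Notes in Math.\ \textbf{862} (1981), 26--92.

\bibitem{GG} M.\ Green and P.\ Griffiths, {\em Algebraic cycles and singularities of normal functions}, in: Algebraic cycles and motives I, LMS Lecture Note Ser.\ \textbf{343} (2007), 206--263.

\bibitem{hain-torelli} R.\ Hain, {\em Torelli groups and geometry of moduli spaces of curves}, in: Current topics in complex algebraic geometry, MSRI Publ.\ \textbf{28} (1995), 97--143.

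\bibitem{hain-normal} R.\ Hain, {\em Normal functions and the geometry of moduli spaces of curves}, in: Handbook of moduli I, Int.\ Press, 2013, 527--578.

\bibitem{hain-reed} R.\ Hain and D.\ Reed, {\em Geometric proofs of some results of Morita}, J.\ Alg.\ Geom.\ \textbf{10} (2001), 199--217.

\bibitem{harer} J.\ Harer, {\em The second homology group of the mapping class group of an orientable surface}, Invent.\ Math.\ \textbf{72} (1983), 221--239.

\bibitem{ivanov} N.\ V.\ Ivanov, {\em Fifteen problems about the mapping class groups}, Proc.\ Sympos.\ Pure Math.\ \textbf{74} (2006), 71--80.

\bibitem{johnson} D.\ Johnson, {\em The structure of the Torelli group III}, Topology \textbf{24} (1985), 127--144.

\bibitem{KMPS} T.\ Kr\"amer, F.\ Meng, M.\ Popa and S.\ Schreieder, {\em The generic vanishing conjecture and singularities of theta divisors}, Preprint 2026, arXiv:2611.24361.

\bibitem{looijenga} E.\ Looijenga, {\em Smooth Deligne--Mumford compactifications by means of Prym level structures}, J.\ Alg.\ Geom.\ \textbf{3} (1994), 283--293.

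\bibitem{mok-to} N.\ Mok and W.-K.\ To, {\em Eigensections on Kuga families of abelian varieties, and finiteness of their Mordell--Weil groups}, J.\ Reine Angew.\ Math.\ \textbf{444} (1993), 29--78.

\bibitem{mumford} D.\ Mumford, {\em On the Kodaira dimension of the Siegel modular variety}, Lecture Notes in Math.\ \textbf{997} (1983), 348--375.

\bibitem{putman} A.\ Putman, {\em A note on the abelianizations of finite-index subgroups of the mapping class group}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{138} (2010), 753--758.

\bibitem{ran} Z.\ Ran, {\em On subvarieties of abelian varieties}, Invent.\ Math.\ \textbf{62} (1981), 459--479.

\bibitem{saito} M.\ Saito, {\em Mixed Hodge modules}, Publ.\ RIMS \textbf{26} (1990), 221--333.

\bibitem{saito-nf} M.\ Saito, {\em Admissible normal functions}, J.\ Alg.\ Geom.\ \textbf{5} (1996), 235--276.

\bibitem{schreieder} S.\ Schreieder, {\em Decomposable theta divisors and generic vanishing}, arXiv:1602.06226.

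\bibitem{silverberg} A.\ Silverberg, {\em Mordell--Weil groups of generic abelian varieties}, Invent.\ Math.\ \textbf{81} (1985), 71--106.

\bibitem{zucker} S.\ Zucker, {\em Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann.\ Math.\ \textbf{109} (1979), 415--476.

\end{thebibliography}
\end{document}
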